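\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\p{\mathfrak p}
\def\F{\mathcal F}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\U{U}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\hgt{ht}

\begin{document}

\title[Generating finite index subgroups of uniform lattices]{Generating sets of bounded size for finite index subgroups of uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lubotzky asked whether $\SL(n,\Z)$, $n\ge3$, has arbitrarily deep finite index subgroups with two generators. The known results on this problem rely on unipotent elements. We treat uniform lattices, which have none. Let $\Gamma$ be an arithmetic group defined by an anisotropic Hermitian form in at least ten variables over any division algebra with involution, of rank at least two at some archimedean place. We find $g_1,\ldots,g_N\in\Gamma$ such that $\langle g_1^m,\ldots,g_N^m\rangle$ has finite index for all $m\ge1$. This includes lattices of real rank two in $\SO(n,2)$, $\SU(n,2)$ and $\Sp(n,2)$. For $S$-arithmetic groups, real rank one suffices once $S$ contains a finite place.
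\end{abstract}

\maketitle

\section{introduction}

In a non-abelian free group, passing to a proper subgroup of finite index always increases the number of generators. Lubotzky \cite{Lu86} asked whether $\SL(n,\Z)$, $n\ge3$, lies at the opposite extreme, with a two-generated finite index subgroup inside every finite index subgroup. Meiri \cite{Me17} proved that it does. For a general lattice, the first problem is whether there is any bound at all.

\begin{ques}\label{ques}
Let $\Gamma$ be an irreducible lattice of higher rank. Is there a number $N$ such that every finite index subgroup of $\Gamma$ has a finite index subgroup with $N$ generators?
\end{ques}

The literature treats non-uniform and uniform lattices very differently:
\begin{enumerate}
\item Raghunathan \cite{Ra76}, Venkataramana \cite{Ve94}: If $\Gamma$ is a non-uniform lattice in a real group, then lattices in two opposite maximal unipotent subgroups of $\Gamma$ generate a finite index subgroup. So the answer is positive in this case.
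\item Sharma--Venkataramana \cite{SV05}: For such $\Gamma$ one can take $N=3$. The value $N=2$ for $\SL(n,\Z)$ in \cite{Me17} was preceded by examples of Long and Reid \cite{LR11} in $\SL(3,\Z)$.
\item Lubotzky--Slutsky \cite{LS22}: The results in (2) lead to essentially optimal bounds for the number of generators of a non-uniform lattice in terms of its covolume.
\item Ab\'ert--Gelander--Nikolov \cite{AGN17}, Fraczyk--Mellick--Wilkens \cite{FMW23}, Slutsky \cite{Sl26}: The bounds which cover uniform lattices are sublinear in the covolume, and tend to infinity with it.
\end{enumerate}
We know of no published answer to Question \ref{ques} for a uniform lattice.

Let $k$ be a number field. Let $D$ be a finite dimensional division algebra with an involution whose fixed field in the center of $D$ is $k$. We allow $D=k$. Let $S$ be a finite set of places of $k$ containing the archimedean ones. We prove:

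\begin{thm}\label{main}
Let $V$ be an anisotropic Hermitian space over $D$ of dimension $n\ge10$, and let $G=\SU(V)$. Assume that $G(k_v)$ is non-compact for some archimedean $v$, and that $\mathrm{rank}_{k_w}G\ge2$ for some $w\in S$. Then every $S$-arithmetic subgroup $\Gamma$ of $G(k)$ contains elements $g_1,\ldots,g_N$ such that
$$[\Gamma:\langle g_1^m,\ldots,g_N^m\rangle]<\infty\quad\text{for all } m\ge1.$$
\end{thm}

Any finite index subgroup contains all the $g_i^m$ for a suitable $m$, so Question \ref{ques} has a positive answer for $\Gamma$. The theorem applies to the uniform lattices in $\SO(r,s)$, $\SU(r,s)$ and $\Sp(r,s)$ defined by forms in $r+s\ge10$ variables, as soon as $r,s\ge2$. This condition on the real rank is sharp: in a uniform lattice of rank one, any $N$ elements of a sufficiently deep finite index subgroup generate a free group \cite{KW03}. The rank assumption is automatic if $S$ contains a finite place. So the theorem also covers irreducible lattices in groups such as $\SO(r,1)\times\SO_{r+1}(\Q_\ell)$, $r\ge9$.

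We write $d(\cdot)$ for the minimal number of (topological) generators and $\widehat\Lambda$ for the profinite completion of $\Lambda$.

\begin{cor}\label{cor}
\begin{enumerate}
\item The conclusion of Theorem \ref{main} holds for every lattice in an adjoint simple Lie group of real rank at least two and of type $B_l$ with $l\ge5$, or of type $C_l$ or $D_l$ with $l\ge10$.
\item In Theorem \ref{main}, $d(\widehat\Lambda)\le d(\Lambda)\le d(\widehat\Lambda)+N$ for every finite index subgroup $\Lambda$ of $\Gamma$.
\item If moreover $D$ is a field or a quaternion algebra over $k$, then $d(\Lambda)=O_\Gamma(1+\log[\Gamma:\Lambda])$.
\end{enumerate}
\end{cor}

The number $N$ depends on $\Gamma$ and is not effective. We do not show that it can be lowered to two. We also do not treat forms in fewer than ten variables, inner forms of type $A$, exceptional groups, or products of real groups of rank one.

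The proof replaces the commutator relations between unipotent elements by a single identity, equation \eqref{identity} below. If one operator acts on two orthogonal isometric planes, then the resulting operator on their sum is unchanged when the pair of planes is rotated. The identity does not depend on the operator, and this gives the uniformity in $m$. The main work is to show that it generates an infinite $\Gamma$-invariant family of planes from finitely many. This is done by descent on the archimedean size of a plane. In real rank two the archimedean places leave too little room to find the rational planes needed for the descent. We create room by prescribing large denominators at an auxiliary prime, and apply Ratner's theorem at that prime.

Some of these ideas have precedents. Identities like \eqref{identity} are familiar from the factorization of polynomial loops in unitary groups \cite{PS86}. Testing finite generation at points at infinity is in the spirit of Bieri and Geoghegan \cite{BG03}. Ellenberg and Venkatesh \cite{EV08} applied Ratner's theorem at an auxiliary prime to representations of quadratic forms.

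One motivation for \cite{Me17} was to understand when a Zariski-dense subgroup of a lattice is thin. The usual way to produce thin groups is to raise a few elements to high powers. Theorem \ref{main} gives tuples of semisimple elements for which no power is high enough.

\section{proof of Theorem \ref{main}}

The conclusion is a commensurability invariant, since the $g_i$ may be replaced by powers. A subscript $v$ denotes completion at the place $v$. We write $k_\infty=k\otimes\R$, and $\A$ for the adeles of $k$. The adjoint of a $D$-linear map $\varphi$ between Hermitian spaces is denoted by $\varphi^*$.

\subsection*{Local forms}
We recall some standard facts, see \cite{Sc85,PR94}. Call an archimedean place $v$ \emph{signed} if Morita equivalence turns $V_v$ into a Hermitian space over $\R$, $\C$ or $\mathbb H$ with the usual conjugation. This space has dimension $\delta n$ for some $\delta=\delta_v\ge1$. We normalize its signature $(r_+,r_-)$ so that $r_+\ge r_-$, and thus $r_+\ge5\delta$. At the other archimedean places, a non-degenerate Hermitian module is determined by the underlying module.

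At a finite place, the anisotropic kernel of a form has dimension at most four after Morita equivalence. For $V_v$ it has dimension at most two for almost all $v$. A hyperbolic free module of rank four contains a copy of every non-degenerate Hermitian free module of rank two.

By weak approximation on the Grassmannian, choose a subspace $W\subset V$ of dimension two such that:
\begin{itemize}
\item $W_v$ has exactly one negative direction if $v$ is signed and $r_-\ge2$;
\item $W_v$ is positive definite if $v$ is signed and $r_-\le1$;
\item $W_v$ is hyperbolic if $v\in S$ is finite.
\end{itemize}
Then $\SU(W^\perp)(k_\infty)$ is non-compact, and $W_v$ embeds isometrically in $W_v^\perp$ for every $v$.

Let $X$ be the $k$-variety of isometric embeddings $\iota:W\to V$, defined by $\iota^*\iota=1$. Let $\iota_0\in X(k)$ be the inclusion. For a point $\iota$ of $X$ put
$$X_\iota=\{\kappa\in X\mid \iota^*\kappa=0\}.$$
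For $\iota\in X(k)$, let $M_\iota$ be the simply connected cover of $\SU((\iota W)^\perp)$. The variety $X_\iota$ is homogeneous under $M_\iota$, with semisimple simply connected stabilizers. Therefore it satisfies the Hasse principle \cite{Bo93}, so $X_\iota(k)\ne\emptyset$. By Kneser's vanishing theorem, $M_\iota(k_v)$ is transitive on $X_\iota(k_v)$ for finite $v$. By Witt's theorem and real approximation in $\SU((\iota W)^\perp)$, the set $X_\iota(k)$ is dense in $X_\iota(k_\infty)$. Hence
\begin{equation}\label{orbits}
X_\iota(\A)=M_\iota(\A)\cdot X_\iota(k).
\end{equation}
Strong approximation for $M_\iota$ shows that $X_\iota(k)$ is dense in the finite adelic points of $X_\iota$. The same holds for $X$.

\subsection*{The family of planes}
Fix $\kappa_0\in X_{\iota_0}(k)$ and an order $\mathcal O$ of $D$ stable under the involution. Choose free $\mathcal O$-lattices $L_W$ in $W$ and $L''$ in $(\iota_0W+\kappa_0W)^\perp$, and put
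$$L=\iota_0L_W\oplus\kappa_0L_W\oplus L''.$$
For finite $v$ let $K_v$ be the stabilizer of $L_v$ in $\U(V)(k_v)$.

Call a finite place $v$ \emph{regular} if it is odd and unramified over $\Q$, the reduction of $\mathcal O$ at $v$ is semisimple, and $L_v$ is unimodular. Almost all places are regular. At a regular place, Witt's theorem over the residue field and Hensel's lemma give the following statement.
\begin{quote}
(W) Two split injections $L_{W,v}\to L_v$ which induce the same form on $L_{W,v}$ lie in the same $K_v$-orbit.
\end{quote}

Fix a prime $p=x_1^2+x_2^2$, with $x_1,x_2\in\Z$, such that all places $\p\mid p$ are regular. Put
$$c=\frac{x_1^2-x_2^2}{p},\qquad s=\frac{2x_1x_2}{p},\qquad b=\frac{x_2}{x_1}.$$
Then $c,s\ne0$, the number $b$ is a $p$-adic unit, and
\begin{equation}\label{numbers}
c^2+s^2=1,\qquad c+sb=1,\qquad -s+cb=-b.
\end{equation}

If $\kappa\in X_\iota$, then $\kappa$, $c\iota+s\kappa$ and $-s\iota+c\kappa$ belong to $X$. We call them the \emph{neighbors of $\iota$ along $\kappa$}. A subset $\mathcal C\subset X(k)$ is \emph{saturated} if it contains $\iota$ whenever it contains the three neighbors of $\iota$ along some $\kappa\in X_\iota(k)$. The \emph{saturation} of a set is the least saturated set containing it. Saturation commutes with the action of $\U(V)(k)$.

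For finite $v\nmid p$ put $\Omega_v=K_v\iota_0$. For $\p\mid p$ and $a\ge1$ put
$$\Omega_\p^a=\{\iota\in X(k_\p)\mid p^a\iota\text{ is a split injection } L_{W,\p}\to L_\p\}.$$
Define
$$\F_a=\{\iota\in X(k)\mid \iota\in\Omega_v\text{ for finite }v\nmid p,\ \ \iota\in\Omega^a_\p\text{ for }\p\mid p\}.$$
This set is invariant under the arithmetic group $\Gamma_0=G(k)\cap\prod_{v<\infty}K_v$.

\begin{prop}\label{prop}
For some $a\ge1$, the set $\F_a$ is non-empty and is contained in the saturation of a finite subset $\{\iota_1,\ldots,\iota_N\}$ of $\F_a$.
\end{prop}

The proposition is proved in the next section.

\subsection*{Deduction of the theorem}
We may assume that $\Gamma=G(k)\cap\prod_{v\notin S}K_v$. For $y\in\SU(W)(k)$ and $\iota\in X(k)$ put
$$y^\iota=1+\iota(y-1)\iota^*\in G(k).$$
This element acts as $y$ on $\iota W$ and trivially on $(\iota W)^\perp$. We have $\gamma y^\iota\gamma^{-1}=y^{\gamma\iota}$ for $\gamma\in G(k)$. If $\kappa\in X_\iota(k)$, then $c\iota+s\kappa$ and $-s\iota+c\kappa$ are orthogonal, and
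\begin{equation}\label{identity}
y^{\iota}\,y^{\kappa}=y^{c\iota+s\kappa}\,y^{-s\iota+c\kappa}.
\end{equation}
Indeed, both sides equal $1+\iota(y-1)\iota^*+\kappa(y-1)\kappa^*$.

Let $S'$ consist of $w$ and the finite places in $S$. By the choice of $W$, the group $\SU(W)$ has positive rank at each place of $S'$. Weak approximation gives a maximal $k$-torus of $\SU(W)$ with the same property. This torus is $k$-anisotropic. By Dirichlet's unit theorem for tori, it has an $S$-integral point $y$ such that $\langle y\rangle$ is unbounded at every place of $S'$. After replacing $y$ by a power, all the elements $g_j=y^{\iota_j}$ belong to $\Gamma$.

Fix $m\ge1$ and let $\Delta=\langle g_1^m,\ldots,g_N^m\rangle$. By \eqref{identity} applied to $y^m$, the set $\{\iota\mid (y^m)^\iota\in\Delta\}$ is saturated. Thus
$$\Delta=\langle (y^m)^\iota\mid\iota\in\F_a\rangle,$$
and $\Delta$ is an infinite normal subgroup of $\Gamma_1=\Gamma_0\Delta$. By Margulis' normal subgroup theorem \cite{Ma91}, it remains to see that $[\Gamma:\Gamma_1]<\infty$.

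This is clear if $S$ has no finite place. Otherwise we use a well-known argument of Venkataramana. By strong approximation, the closure $J$ of $\Gamma_1$ in $\prod_{v\in S,\,v<\infty}G(k_v)$ is open. Each $J\cap G(k_v)$ is normalized by the unbounded group $\langle g_1^m\rangle$, so it is not compact. By the Tits--Prasad theorem \cite{Pr82}, it has finite index in $G(k_v)$. Hence $\Gamma\cap J$ has finite index in $\Gamma$. Since $J\subset\Gamma_1\prod K_v$, we have $\Gamma\cap J\subset\Gamma_1\Gamma_0=\Gamma_1$. This proves Theorem \ref{main}.

\subsection*{Deduction of Corollary \ref{cor}}
In (1), the non-uniform case follows from \cite{Ra76,Ve94}, by taking generators of two opposite unipotent lattices. For a uniform lattice, apply Margulis' arithmeticity theorem and the classification of classical groups. Up to commensurability and finite kernels, the lattice comes from an anisotropic quadratic form in at least $2l$ variables, or from a Hermitian form in $l$ variables over a quaternion algebra with involution. The second case does not occur in type $B_l$. So Theorem \ref{main} applies.

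For (2), choose $m$ with $\Delta\subset\Lambda$. The group $\Delta$ contains a finite index normal subgroup $\Delta'$ of $\Lambda$. So $\Lambda$ is generated by the $g_j^m$ together with lifts of generators of $\Lambda/\Delta'$.

For (3), pass to the simply connected cover of $G$. Its congruence kernel is finite, by theorems of Kneser, Rapinchuk and Tomanov \cite[\S9.5]{PR94}. By (2), it is enough to bound $d(U)$ for an open subgroup $U$ of index $i$ in the congruence completion. By \cite{Lu95}, $U$ contains a principal congruence subgroup $U'$ of index polynomial in $i$. The numbers $d(U')$ are bounded, and $d(U)\le d(U')+\log_2[U:U']$.

\section{proof of Proposition \ref{prop}}

Fix $\varepsilon>0$ such that $\rho=\max(|c|,|s|)+2\varepsilon<1$.

\subsection*{The archimedean places}
In the next two lemmas $v$ is archimedean.

\begin{lem}\label{complete}
For any choice of norms there is $C>0$ such that every $\iota\in X(k_v)$ equals $g\iota_0$ for some $g\in\U(V)(k_v)$ with $\|g\|\le C(1+\|\iota\|)$.
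\end{lem}

\begin{proof}
Let $e=\iota_0\iota_0^*$ and $e'=1-e$. Cartan decompositions for $W_v$ and $W_v^\perp$ give a Euclidean structure on $V_v$ whose adjoint $\dagger$ preserves $\End_{D_v}(V_v)$, commutes with $*$ and fixes $e$. We use operator norms and real traces. Both are invariant under $*$.

Among the $g$ with $g\iota_0=\iota$, which exist by Witt's theorem, choose one minimizing $\tr(g^\dagger g)$. Put $P=g^\dagger g$, so that $P^*=P^{-1}$, and put $Q=P-P^*$. The element $Y=e'Qe'$ lies in the Lie algebra of the stabilizer of $\iota_0$. Minimality gives $\tr(PY)=0$, and applying $*$ gives $\tr(P^*Y)=0$. Thus $\tr(Y^\dagger Y)=\tr(QY)=0$, so $Y=0$ and $Q=Qe+eQe'$. Since $\|g\|\ge1$, we get
$$\|g\|^2-1\le\|Q\|\le2\|Qe\|\le4\|Pe\|\le4\|g\|\,\|ge\|.$$
Hence $\|g\|\le1+4\|\iota\iota_0^*\|$.
\end{proof}

\begin{lem}\label{small}
There is a norm $\|\cdot\|_v$ on $\Hom_{D_v}(W_v,V_v)$ with the following property. If $\Phi\in\End_{D_v}(V_v)$ satisfies $\Phi\Phi^*=0$, and $\iota\in X(k_v)$, then
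$$\inf_{\kappa\in X_\iota(k_v)}\|\Phi\kappa\|_v\le\varepsilon\|\Phi\iota\|_v.$$
\end{lem}

\begin{proof}
Let $V'=(\iota W_v)^\perp$ and $\Psi=\Phi|_{V'}$. Then $\Psi\Psi^*=-(\Phi\iota)(\Phi\iota)^*$. Write the image of $\Psi^*$ as $Y\oplus Y_0$, where $Y_0$ is its radical and $Y$ is non-degenerate. Let $\Psi_0$ be the composition of $\Psi$ with the orthogonal projection $V'\to Y$.

For $t>0$ there is an isometry $u_t$ of $V'$ which fixes $Y$ pointwise and multiplies $Y_0$ by $t$. As $t\to0$ we have $\Psi u_t^*\to\Psi_0$. So it is enough to find $\kappa\in X_\iota(k_v)$ with $\|\Psi_0\kappa\|_v\le\varepsilon\|\Phi\iota\|_v$. Note that $\Psi_0\Psi_0^*=\Psi\Psi^*$ and that $\Psi$ is injective on $Y$. Thus $Y$ is isomorphic as a module to the image of $\Psi\Psi^*$, which is a subquotient of $W_v$.

If $v$ is not signed, it follows that $Y^\perp\cap V'$ contains a copy of $W_v$. So we can arrange that $\Psi_0\kappa=0$, and any norm will do.

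Let $v$ be signed, and work over $\R$, $\C$ or $\mathbb H$. Write $W_v=W^+\perp W^-$ with $W^+$ positive definite, $W^-$ negative definite and $\dim W^-\le1$. Give the target $V_v$ a positive definite form and define
$$\|\varphi\|_v=\varepsilon^{-1}\|\varphi|_{W^+}\|_{\rm op}+\|\varphi|_{W^-}\|_{\rm op}.$$
Let $A$ and $B$ be the restrictions of $\Phi\iota$ to $W^+$ and $W^-$. By simultaneous diagonalization, $Y$ has an orthogonal basis $(y_j)$ with $\langle y_j,y_j\rangle=\sigma_j=\pm1$, such that the vectors $\Psi y_j$ are orthogonal for the definite form. Writing $\dagger$ for adjoints with respect to the definite forms, we have
$$\sum_j\sigma_j(\Psi y_j)(\Psi y_j)^\dagger=BB^\dagger-AA^\dagger.$$
The non-zero eigenvalues of this operator are the numbers $\sigma_j\|\Psi y_j\|^2$. So at most one $\sigma_j$ is positive, and $\|\Psi y_j\|\le\|A\|_{\rm op}$ whenever $\sigma_j=-1$.

The space $Y^\perp\cap V'$ has at least $r_+-2\delta-1\ge2\delta$ positive directions. If $W^-\ne0$ and some $\sigma_j=-1$, let $\kappa$ map $W^+$ into $Y^\perp\cap V'$ and a unit vector of $W^-$ to $y_j$. If $W^-\neq0$ and no $\sigma_j$ is negative, then $Y^\perp\cap V'$ has $r_--1\ge1$ negative directions. In this case, and also when $W^-=0$, let $\kappa$ map all of $W_v$ into $Y^\perp\cap V'$. In every case $\|\Psi_0\kappa\|_v\le\|A\|_{\rm op}\le\varepsilon\|\Phi\iota\|_v$.
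\end{proof}

From now on $\|\iota\|=\sum_{v\mid\infty}\|\iota\|_v$ for $\iota\in X(k)$.

\subsection*{Passing to a limit}
Fix $i\in\Z_p$ with $i^2=-1$. For $\p\mid p$ put
$$e_0=\tfrac12(\iota_0-i\kappa_0),\qquad f_0=\iota_0+i\kappa_0.$$
The involution is $k_\p$-linear, so $e_0^*e_0=f_0^*f_0=0$ and $f_0^*e_0=1$. Also $\iota_0=e_0+\frac12f_0$. Let $d_a$ be the isometry of $V_\p$ which multiplies $e_0W_\p$ by $p^{-a}$, multiplies $f_0W_\p$ by $p^a$, and fixes the orthogonal complement of their sum. Then $p^ad_a\iota_0=e_0+\frac12p^{2a}f_0$ is a split injection. Using (W), we obtain
\begin{equation}\label{da}
\Omega_\p^a=K_\p d_a\iota_0,\qquad \lim_{a\to\infty}p^ad_a=e_0f_0^*.
\end{equation}
In particular, every $\F_a$ is non-empty by strong approximation.

Suppose that the proposition is false. The set $\F_a$ lies in a lattice, so its norm-bounded subsets are finite. For each $a$ choose $\tau_a\in\F_a$ of least norm outside the saturation of $\{\iota\in\F_a\mid\|\iota\|\le a\}$. Then $\|\tau_a\|>a$, and
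\begin{equation}\label{minimal}
\tau_a\text{ is not in the saturation of }\{\iota\in\F_a\mid\|\iota\|<\|\tau_a\|\}.
\end{equation}

Write $\tau_a=q_a\iota_0$ with $q_a\in\U(V)(\A)$. We choose the components of $q_a$ in $K_v$ for finite $v\nmid p$, in $K_\p d_a$ for $\p\mid p$, and by Lemma \ref{complete} for archimedean $v$. By Witt's theorem we also have $\tau_a=\gamma_a\iota_0$ with $\gamma_a\in\U(V)(k)$. Then $\mu_a=q_a^{-1}\gamma_a$ belongs to $\U(W^\perp)(\A)$.

Since $W^\perp$ is anisotropic, $\U(W^\perp)(\A)/\U(W^\perp)(k)$ is compact. After changing the $\gamma_a$ and passing to a subsequence, we may therefore assume that $\mu_a\to\mu$ in $\U(W^\perp)(\A)$. By Lemma \ref{complete} and \eqref{da}, along a further subsequence,
\begin{equation}\label{limits}
\gamma_a/\|\tau_a\|\to\Phi_v\quad(v\mid\infty),\qquad p^a\gamma_a\to u_\p e_0\zeta_\p\quad(\p\mid p).
\end{equation}
Here $u_\p\in K_\p$ and $\zeta_\p=f_0^*\mu_\p:V_\p\to W_\p$. Since $\gamma_a\gamma_a^*=1$, we have $\Phi_v\Phi_v^*=0$. Also $\zeta_\p\zeta_\p^*=0$ and $\zeta_\p\iota_0=1$.

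Define the \emph{height} of $\iota\in X(k_\infty)$ by $\hgt(\iota)=\sum_{v\mid\infty}\|\Phi_v\iota\|_v$. Call $\iota\in X(k)$ \emph{admissible} if
\begin{equation}\label{adm}
\mu_v\iota\in\Omega_v\ \text{ for finite }v\nmid p,\qquad \zeta_\p\iota\in\GL(L_{W,\p})\ \text{ for }\p\mid p.
\end{equation}
The point $\iota_0$ is admissible.

If $\iota$ is admissible, then $\gamma_a\iota\in\F_a$ for all large $a$ in the subsequence. At $\p\mid p$ this follows from \eqref{limits}, because split injections form an open set. At the other finite places it holds because $\gamma_a\mu^{-1}=q_a(\mu_a\mu^{-1})$ eventually lies in all the $K_v$ at once. Moreover, $\|\gamma_a\iota\|/\|\tau_a\|\to\hgt(\iota)$. Applying $\gamma_a$ to the following claim therefore contradicts \eqref{minimal}.

\medskip
\noindent{\bf Claim.} \emph{The point $\iota_0$ lies in the saturation of a finite set of admissible points of height less than $1$.}
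\medskip

The rest of the paper proves the claim.

\subsection*{The finite places}
Let $\iota$ be admissible. For finite $v$, let $O_v$ be the set of $\kappa\in X_\iota(k_v)$ such that the three neighbors of $\iota$ along $\kappa$ satisfy condition \eqref{adm} at $v$.

\begin{lem}\label{local}
The set $\prod_{v<\infty}O_v$ is a non-empty open subset of the finite adelic points of $X_\iota$.
\end{lem}

\begin{proof}
Each $O_v$ is open. By (W), for almost all $v$ it consists of all integral points. It remains to show that $O_v\ne\emptyset$ for every $v$.

If $v\nmid p$, then $c$ and $s$ are integral at $v$. By the shape of $L$, the neighbors of $\iota_0$ along $\kappa_0$ lie in $K_v\iota_0$. Writing $\mu_v\iota=g\iota_0$ with $g\in K_v$, we get $\mu_v^{-1}g\kappa_0\in O_v$.

Let $\p\mid p$. Put $\zeta=\zeta_\p$, $u=\zeta\iota$ and $Z=\zeta^*W_\p$. The module $Z$ is totally isotropic and free of rank two, and $\iota W_\p\oplus Z$ is hyperbolic of rank four. Its orthogonal complement $V_1$ has rank $n-4\ge6$ and the same anisotropic kernel as $V_\p$. As $\p$ is regular, this kernel has dimension at most two. So $V_1$ contains a hyperbolic module of rank four, and there is an injection $\theta:W_\p\to V_1$ with $\theta^*\theta=1+b^2$.

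The map $\eta=\iota-\zeta^*(u^*)^{-1}$ satisfies $\iota^*\eta=0$, $\eta^*\eta=-1$ and $\zeta\eta=u$. Thus
\begin{equation}\label{partner}
\kappa=b\eta+\theta
\end{equation}
belongs to $X_\iota(k_\p)$. By \eqref{numbers}, the compositions of $\zeta$ with the three neighbors are $bu$, $u$ and $-bu$. These lie in $\GL(L_{W,\p})$.
\end{proof}

Fix one place $\p\mid p$, and keep the notation $\zeta$, $Z$, $V_1$ of this proof. Note that $Z$ does not depend on $\iota$. Call $\iota\in X(k)$ \emph{generic} if
$$V\cap(\iota W_\p+Z)=\iota W.$$

For admissible $\iota$, let $H_\iota$ be the subgroup of $M_\iota(k_\p)$ generated by the one-parameter unipotent subgroups which fix $\iota W_\p+Z$ pointwise. Since $V_1$ is isotropic, the Lie algebra of $H_\iota$ is $\mathfrak{su}(V_1)$. We have $\zeta h=\zeta$ for $h\in H_\iota$, so $H_\iota$ preserves $O_\p$.

\begin{lem}\label{generic}
Let $\iota$ be admissible. There is a proper closed $k$-subvariety of $X_\iota$ such that, for all $\kappa\in X_\iota(k)$ outside it, the three neighbors of $\iota$ along $\kappa$ are generic.
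\end{lem}

\begin{proof}
We first find a subspace $R\subset V$ of dimension at most six and a non-zero $x_0\in V$ such that every non-generic $\lambda\in X(k)$ satisfies
\begin{equation}\label{alternative}
\lambda W\cap R\ne0\qquad\text{or}\qquad x_0\in\lambda W_\p+Z.
\end{equation}
For a submodule $Y\subset V_\p$, let $[Y]$ be the least $D$-subspace of $V$ whose completion contains $Y$.

Let $\lambda$ be non-generic. Choose $x\in V\setminus\lambda W$ and $z\in Z$ with $x-z\in\lambda W_\p$. The module $Y_\lambda=zD_\p$ is free of rank one. Put $R_\lambda=[Y_\lambda]$. Then
$$R_\lambda\subset\lambda W\oplus xD\subset\lambda W_\p+Z.$$
The space $R_\lambda$ is not a line, because $Y_\lambda$ is isotropic and $V$ is anisotropic. Thus $\dim R_\lambda\in\{2,3\}$ and $R_\lambda\cap\lambda W\ne0$. If $\dim[Z]\le6$, we may take $R=[Z]$ and any $x_0$.

Assume that $\dim[Z]>6$. For non-generic $\lambda$ and $\lambda'$ we then have $Y_\lambda+Y_{\lambda'}\ne Z$. Hence $Y_\lambda\cap Y_{\lambda'}\ne0$, and so $R_\lambda\cap R_{\lambda'}\ne0$. Choose non-generic $\lambda_1,\lambda_2$ with $\lambda_2W\cap R_{\lambda_1}=0$. (If there are none, then $R=0$ or $R=R_{\lambda_1}$ will do.) Then $R_{\lambda_1}\cap R_{\lambda_2}$ is a line $x_0D$. Put $R=R_{\lambda_1}+R_{\lambda_2}$.

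If $\lambda$ is non-generic and $\lambda W\cap R=0$, then $R_\lambda\cap R$ has dimension at most one and meets both $R_{\lambda_1}$ and $R_{\lambda_2}$ non-trivially. So it equals $x_0D$. This proves \eqref{alternative}.

Now let $\lambda=\alpha\iota+\beta\kappa$ be one of the three neighbors, so that $\beta\ne0$. The variety $X_\iota$ is geometrically irreducible. It is therefore enough to show that neither condition in \eqref{alternative} holds for a Zariski-dense set of $\kappa$.

Let $R'$ be the projection of $R$ to $(\iota W)^\perp$. The first condition implies $\kappa W\cap R'\ne0$, which is a closed condition. The space $R'$ is non-degenerate and has codimension at least $n-8\ge2$ in $(\iota W)^\perp$. So over $\bar k$ some $\kappa$ has image orthogonal to $R'$, and the closed condition is proper.

For the second condition we work over $k_\p$. Let $\theta_\kappa$ be the component of $\kappa$ in $V_1$. Restrict to the Zariski-open set where $\zeta\lambda$ is invertible and $\theta_\kappa$ is injective. This set is $H_\iota$-invariant and contains the point \eqref{partner}. Suppose that $x_0=\lambda t+z$ with $t\in W_\p$ and $z\in Z$. Then $t=(\zeta\lambda)^{-1}\zeta x_0$. Also $t\ne0$, since $x_0$ is anisotropic. So we may assume that $\zeta x_0\ne0$. The component of $x_0$ in $V_1$ must then equal the non-zero vector
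$$\beta\,\theta_\kappa(\zeta\lambda)^{-1}\zeta x_0 .$$
Replacing $\kappa$ by $h\kappa$, with $h\in H_\iota$, applies $h$ to this vector. As $H_\iota$ fixes no non-zero vector of $V_1$, this equality is again a proper closed condition.
\end{proof}

\subsection*{Ratner's theorem}
We use the theorem of Ratner \cite{Ra95} and Margulis--Tomanov \cite{MT94} in the arithmetic form given by Tomanov \cite[Theorem 1]{To00}. Let $\mathbf M$ be a semisimple $\Q$-group, $T$ a finite set of places of $\Q$ containing $\infty$, and $\Sigma$ a $T$-arithmetic subgroup. Suppose that $H\subset\mathbf M(\Q_T)$ is generated by one-parameter unipotent subgroups. Then there are a connected $\Q$-subgroup $\mathbf P$ and a finite index subgroup $P'$ of $\mathbf P(\Q_T)$ such that $H\subset P'$ and $\overline{H\Sigma}=P'\Sigma$.

\begin{lem}\label{dense}
If $\iota$ is admissible and generic, then $H_\iota\cdot X_\iota(k)$ is dense in $X_\iota(\A)$.
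\end{lem}

\begin{proof}
Put $V'=(\iota W)^\perp$, $\mathfrak m=\mathfrak{su}(V')$ and $\mathfrak h=\mathfrak{su}(V_1)$. We first show that a $k$-subalgebra $\mathfrak l\subset\mathfrak m$ with $\mathfrak h\subset\mathfrak l_\p$ equals $\mathfrak m$.

Since $V'$ is anisotropic, $\mathfrak m$ has no non-zero nilpotent elements. Hence $\mathfrak l$ is reductive. Extend scalars to $\bar k_\p$. Then $\mathfrak m$ is $\mathfrak{so}(E)$, $\mathfrak{sp}(E)$ or $\mathfrak{sl}(E)$ for a vector space $E=E_1\oplus E_0$. The algebra $\mathfrak h$ is the algebra of the same kind on $E_1$, and $\dim E_1\ge\max(6,\frac34\dim E)$. Let $\mathfrak s$ be the ideal of $\mathfrak l$ generated by $\mathfrak h$. It is semisimple, and it is generated as a Lie algebra by $[\mathfrak h,\mathfrak l]$.

In the orthogonal case, $\mathfrak m=\wedge^2E_1\oplus(E_1\otimes E_0)\oplus\wedge^2E_0$ is the isotypic decomposition under $\mathfrak h$. So $[\mathfrak h,\mathfrak l]=\wedge^2E_1\oplus(E_1\otimes F)$ for a subspace $F\subset E_0$. Thus $\mathfrak s=\wedge^2E_2$, where $E_2=E_1\oplus F$. The subspace $\mathrm{rad}(E_2)\wedge E_2$ is a nilpotent ideal of $\mathfrak s$, so $E_2$ is non-degenerate. The symplectic case is the same, with symmetric squares.

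In the linear case, the same argument shows that $\mathfrak s$ is the traceless part of $(E_1\oplus F)\otimes(E_1^\vee\oplus F')$, for subspaces $F\subset E_0$ and $F'\subset E_0^\vee$. Semisimplicity forces $F$ and $F'$ to pair perfectly.

In all cases, then, $\mathfrak s$ is the classical Lie algebra of a direct summand $E_2\supset E_1$ of $E$, and it kills a complement of $E_2$. It is the unique simple ideal of $\mathfrak l$ whose rank exceeds half the rank of $\mathfrak m$. Therefore it is defined over $k$. The vectors of $V'$ killed by $\mathfrak s$ are killed by $\mathfrak h$, so they lie in $V'\cap(\iota W_\p+Z)$. This space is zero, because $\iota$ is generic. Hence $E_2=E$ and $\mathfrak l=\mathfrak m$.

The conclusion also holds for a $\Q$-subalgebra $\mathfrak q\subset\mathfrak m$ with $\mathfrak h\subset\mathfrak q\otimes\Q_p$. Indeed, $\mathfrak l=\bigcap_{t\in k^\times}t\mathfrak q$ is a $k$-subalgebra, and its completion contains $\mathfrak h$ because $\mathfrak h$ is a $k_\p$-subspace.

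Apply Ratner's theorem to $\mathbf M=\mathrm{Res}_{k/\Q}M_\iota$ and $H=H_\iota$, with $p\in T$. We have just shown that $\mathbf P=\mathbf M$. The group $M_\iota$ is simply connected and isotropic at all finite places, so $\mathbf M(\Q_T)$ has no proper finite index subgroup. Thus $H_\iota\Sigma$ is dense in $\mathbf M(\Q_T)$, for every such $T$ and $\Sigma$. This means that $H_\iota M_\iota(k)$ is dense in $M_\iota(\A)$. The lemma follows from \eqref{orbits}.
\end{proof}

\subsection*{The descent}
Let $\iota$ be admissible. Choose a finite place $v_0\nmid p$, and remove from $O_{v_0}$ the points of the subvariety of Lemma \ref{generic}. Since $X_\iota$ is smooth and geometrically irreducible, what remains of $\prod_{v<\infty}O_v$ is a non-empty open set $O$. It is $H_\iota$-invariant. For every rational $\kappa\in O$, the neighbors of $\iota$ along $\kappa$ are admissible and generic.

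By strong approximation, $O$ contains a rational point. Taking $\iota=\iota_0$, we see that $\iota_0$ lies in the saturation of three admissible generic points. We have no control over their heights, and need none.

Now let $\iota$ be admissible and generic, with $\hgt(\iota)>0$. By Lemma \ref{small}, the open set
$$O_\infty=\{\kappa\in X_\iota(k_\infty)\mid\hgt(\kappa)<2\varepsilon\hgt(\iota)\}$$
is non-empty. The set $O_\infty\times O$ is open in $X_\iota(\A)$ and $H_\iota$-invariant. By Lemma \ref{dense}, it contains a rational point $\kappa$. The neighbors of $\iota$ along $\kappa$ are admissible and generic. By the triangle inequality, their heights are at most $\rho\hgt(\iota)$.

Starting from the three generic points above, repeat this step on every point of height at least $1$. Since $\rho<1$, the process stops after finitely many rounds. This proves the claim, and with it Proposition \ref{prop}. \qed

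\end{document}
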